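\documentclass[runningheads, envcountsame]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\dcut}{{\sc $d$-Cut}}
\newcommand{\mc}{{\sc Matching Cut}}
\newcommand{\mcd}{{\sc Minimum Cut Degree}}
\newcommand{\stc}{{\sc Min Max $s$-$t$ Cut}}
\newcommand{\mmd}{{\sc Min Max Disagreements}}
\newcommand{\NP}{{\sf NP}}
\newcommand{\QP}{{\sf QP}}
\newcommand{\cd}{{\sf cd}}
\newcommand{\tv}{{\sf tv}}
\newcommand{\dom}{{\sf dom}}
\newcommand{\Ex}{\mathbb{E}}

\newtheorem{observation}[theorem]{Observation}
\newtheorem{nclaim}{Claim}
\counterwithin{nclaim}{theorem}
\newenvironment{claimproof}{\par\noindent\textit{Proof of the Claim.}\enspace}{\hfill$\vartriangleleft$\par\medskip}

\begin{document}

\title{Finding $d$-Cuts Approximately:\\ Polylogarithmic Upper and Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Finding $d$-Cuts Approximately}
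\institute{}
\maketitle

\begin{abstract}
A $d$-cut of a graph is an edge cut with at most $d$ edges at each vertex, and a $1$-cut is a matching cut. We study how well the least $d$ for which an $n$-vertex graph has a $d$-cut can be approximated. The best bounds we know of are an $O(\sqrt{n})$-approximation and \NP-hardness of ratios below~$2$. We show that the right answer is polylogarithmic. We give a polynomial-time $O(\log n)$-approximation. We prove that for every $d$ it is \NP-hard to distinguish graphs with a matching cut from graphs with no $d$-cut, even for diameter at most~$3$, and that ratio $\log^{1/2-\varepsilon}n$ is impossible unless \NP\ has quasi-polynomial-time algorithms. We also break the $O(\sqrt{n})$ bound of Charikar, Gupta and Schwartz for cuts with prescribed terminals and, more generally, for min-max correlation clustering in arbitrary weighted graphs. For these problems we obtain ratio $O(\log^4 n)$ in randomized quasi-polynomial time, and ratio $O(n^\varepsilon)$ in randomized polynomial time for every $\varepsilon>0$.
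\keywords{matching cut \and $d$-cut \and approximation \and min-max $s$-$t$ cut \and correlation clustering}
\end{abstract}

\section{Introduction}\label{s-intro}

Let $G=(V,E)$ be a connected graph on $n\geq 2$ vertices, and split $V$ into two non-empty sets. The edges between the two sets form a {\it $d$-cut} if no vertex is incident with more than $d$ of them. For $d=1$ these edges form a matching, and one speaks of a {\it matching cut}. Deciding whether a graph has a $d$-cut is the problem \dcut, which for $d=1$ is called \mc. Chv\'atal~\cite{Ch84} proved that \mc{} is \NP-complete, and Gomes and Sau~\cite{GS21} proved the same for \dcut{} for every fixed $d$.

\medskip
\noindent
{\bf Our Focus.}
The {\it cut degree} $\cd(G)$ is the least $d$ for which $G$ has a $d$-cut, and \mcd{} is the problem of finding a cut that attains this value. In \stc{} the edges have non-negative weights, the cut must separate two given vertices $s$ and $t$, and we minimize the largest weight of cut edges at a vertex. By trying all pairs $s,t$, we can use any algorithm for \stc{} for \mcd{} as well.

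Both problems are covered by a well-known clustering problem~\cite{CGS17,PM18}. We are given a set $V$ of $n$ vertices and two non-negative integer weights $w^+(uv)$ and $w^-(uv)$ for each pair of distinct vertices. For a partition of $V$ into any number of parts, the {\it disagreement} at a vertex $v$ is
\[
\sum_{u\text{ not in the part of }v} w^+(uv)\;+\sum_{u\neq v\text{ in the part of }v} w^-(uv).
\]
The problem \mmd, also called {\it min-max correlation clustering}, asks for a partition that minimizes the largest disagreement. A sufficiently large weight $w^-(st)$ forces $s$ and $t$ apart. In this way we obtain \stc, and also the min-max versions of {\sc Multiway Cut} and {\sc Multicut}.

\medskip
\noindent
{\bf Our Goal.}
The \NP-completeness of \dcut{} only shows that it is hard to tell $d$ from $d+1$. It leaves room for an efficient algorithm that finds a $2$-cut in every graph that has a matching cut. As far as we know, it was equally possible that no efficient algorithm finds even an $n^{0.01}$-cut in such a graph. This leads to the following question:

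\medskip
\noindent
{\it If a graph has a $d$-cut, for which $d'$ can we efficiently find a $d'$-cut?}

\medskip
\noindent
{\bf Existing Results.}
Work on \dcut{} has concentrated on exact algorithms, through parameters~\cite{AS21,GS21} or through restrictions on the input. Lucke, Momeni, Paulusma and Smith~\cite{LMPS24} began a systematic study of such restrictions. They settled the complexity of \dcut{} under every bound on the diameter or radius. For $d\geq 2$, their results and those of Ahn et al.~\cite{AELPS25} also cover $H$-free graphs for almost all graphs~$H$. For diameter and radius the picture is as follows.

\begin{theorem}[\cite{LL19,LMPS24,LPR22}]\label{t-known1}
For every $d\geq 1$, \dcut{} is polynomial-time solvable for diameter at most~$2$ and \NP-complete for diameter at most~$3$. For radius at most~$2$ it is polynomial-time solvable if $d=1$ and \NP-complete if $d\geq 2$.
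\end{theorem}

\noindent
Approximation has been studied in the clustering literature. Puleo and Milenkovic~\cite{PM18} introduced \mmd{} and gave a constant-factor approximation for unweighted complete graphs, that is, for instances in which $w^+(uv)+w^-(uv)=1$ for every pair. Charikar, Gupta and Schwartz~\cite{CGS17} considered arbitrary weights and introduced \stc. Their upper bound and the lower bound of Kalhan, Makarychev and Zhou~\cite{KMZ19} are the best that we know of.

\begin{theorem}[\cite{CGS17,KMZ19}]\label{t-known2}
\mmd, and hence \stc{} and \mcd, can be approximated within $O(\sqrt{n})$ in polynomial time. It is \NP-hard to approximate \stc{} within $2-\varepsilon$ for any $\varepsilon>0$.
\end{theorem}

\noindent
The same lower bound for \mcd{} follows from~\cite{Ch84}. The standard relaxation, in which a cut is replaced by a metric, cannot do better than $\sqrt{n}$; see~\cite{KMZ19}. For example, join $s$ to $t$ by a sequence of $\sqrt{n}$ independent sets of size $\sqrt{n}$, with all edges between consecutive sets. Every cut separating $s$ from $t$ has $\Omega(\sqrt{n})$ edges at some vertex. However, giving every edge length $1/\sqrt{n}$ costs only $O(1)$ per vertex.

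\medskip
\noindent
{\bf Our Results.}
We replace both bounds of Theorem~\ref{t-known2} by powers of $\log n$. Our first algorithm is for the cut degree itself.

\begin{theorem}\label{t-main1}
\mcd{} can be approximated within $O(\log n)$ in deterministic polynomial time.
\end{theorem}

\noindent
Our second algorithm handles terminals, weights and partitions into many parts.

\begin{theorem}\label{t-main2}
\mmd, and hence \stc, has a randomized $O(\log^4 n)$-approximation algorithm that runs in quasi-polynomial time. For every $\varepsilon>0$, it also has a randomized $O(n^{\varepsilon})$-approximation algorithm that runs in polynomial time.
\end{theorem}

\noindent
A polylogarithmic loss cannot be avoided. Let \QP\ be the class of problems that can be decided in quasi-polynomial time, that is, in time $2^{\log^{O(1)}n}$.

\begin{theorem}\label{t-main3}
The following statements hold even for graphs of diameter at most~$3$.
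\begin{enumerate}
\item[(i)] For every $d\geq 1$, it is \NP-hard to distinguish graphs that have a matching cut from graphs that have no $d$-cut.
\item[(ii)] Unless $\NP\subseteq\QP$, no quasi-polynomial-time algorithm approximates \mcd{} within $\log^{1/2-\varepsilon}n$ for any $\varepsilon>0$.
\end{enumerate}
\end{theorem}

\noindent
Theorem~\ref{t-main3} carries over to \stc{} and \mmd. It also applies to randomized algorithms, under the randomized form of the assumption. So, for each of the three problems, the best ratio attainable in randomized quasi-polynomial time is $\log^{\Theta(1)}n$. Moreover, by Theorem~\ref{t-known1}, the task in~(i) is polynomial-time solvable for diameter at most~$2$ and for radius at most~$2$. As the radius never exceeds the diameter, we obtain dichotomies for this task under both parameters.

The proofs build on several earlier ideas. Theorem~\ref{t-main1} uses the fact that the entropy increments of a random walk control the distance between its distributions from neighbouring starting points, as in the work of Benjamini et al.~\cite{BDKY15}. For Theorem~\ref{t-main2} we round a linear program in the style of Sherali and Adams~\cite{SA90}, starting from the exponential-shift clustering of Miller, Peng and Xu~\cite{MPX13}. That clustering cuts few edges at each vertex in expectation, but it may cut very many at a vertex lying between two centres. The new step is to decide between two competing centres by a second clustering, computed recursively from the solution conditioned on these centres being separated. The proof of Theorem~\ref{t-main3} follows the list-decoding approach to promise constraint satisfaction~\cite{AGH17,BBKO21}. Its lists come from an adaptation of Nisan's bound on certificate complexity in terms of block sensitivity~\cite{Ni91}.

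Section~\ref{s-prelim} collects the tools that we need. Section~\ref{s-alg} contains the algorithms and Section~\ref{s-hard} the hardness proof. Section~\ref{s-con} lists open problems.

\section{Preliminaries}\label{s-prelim}

All graphs are finite, simple and undirected. The {\it diameter} of a connected graph is the largest distance between two of its vertices. Its {\it radius} is the least $r$ such that some vertex is within distance $r$ of all others.

We use the colouring terminology of~\cite{LMPS24}. A {\it red-blue $d$-colouring} colours each vertex red or blue, uses both colours, and gives no vertex more than $d$ neighbours of the opposite colour. A set is {\it monochromatic} if its vertices all have the same colour. The following facts are immediate from the definitions.

\begin{observation}\label{o-basic}
A connected graph has a $d$-cut if and only if it has a red-blue $d$-colouring. In such a colouring, a vertex with more than $d$ neighbours of one colour has that colour, and every clique on at least $2d+1$ vertices is monochromatic.
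\end{observation}

For probability distributions $\mu$ and $\nu$ on a finite set, let $\tv(\mu,\nu)=\max_S|\mu(S)-\nu(S)|$. We write $H(\mu)$ for the entropy and $D(\mu\|\nu)$ for the relative entropy, both with natural logarithms. Pinsker's inequality states that $\tv(\mu,\nu)\leq\sqrt{D(\mu\|\nu)/2}$. If $P$ is the transition matrix of a Markov chain, then $P^t_X$ denotes the distribution after $t$ steps from the state $X$.

\begin{lemma}\label{l-walk}
Let $P$ be the transition matrix of a Markov chain with at most $n$ states, and let $M=\lceil 32\ln n\rceil$. If all entries of $P$ are less than $1/2$, then there are distinct states $Y,Y'$ and an integer $0\leq t<M$ with $\tv(P^t_Y,P^t_{Y'})\leq 1/2$.
\end{lemma}

\begin{proof}
Let $h_t=\min_X H(P^t_X)$. As $h_0=0$ and $h_M\leq\ln n$, some $t<M$ satisfies $h_{t+1}-h_t\leq 1/32$. Let $X$ attain $h_{t+1}$, and let $Y$ be a random state with distribution $P^1_X$. Then $P^{t+1}_X=\Ex\, P^t_Y$, and so
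\[
\Ex\, D(P^t_Y\|P^{t+1}_X)=H(P^{t+1}_X)-\Ex\, H(P^t_Y)\leq h_{t+1}-h_t\leq 1/32.
\]
By the inequalities of Pinsker and Jensen, $\Ex\,\tv(P^t_Y,P^{t+1}_X)\leq 1/8$. Hence, $\tv(P^t_Y,P^{t+1}_X)\leq 1/4$ with probability at least $1/2$. No single value of $Y$ has probability at least $1/2$, so this inequality holds for two distinct states. The triangle inequality completes the proof. \qed
\end{proof}

\noindent
The next lemma is due to Miller, Peng, Vladu and Xu~\cite{MPVX15}. We include its short proof.

\begin{lemma}\label{l-shift}
Let $a_1,\ldots,a_n$ be real numbers, and let $\xi_1,\ldots,\xi_n$ be independent exponential random variables with rate $\beta$. For $c>0$ and $j\geq 1$, the probability that at least $j+1$ of the numbers $\xi_i-a_i$ are within $c$ of their maximum is at most $(\beta c)^j$.
\end{lemma}

\begin{proof}
We may assume that $j<n$. Condition on the set $J$ of indices of the $j$ largest numbers and on all $\xi_i$ with $i\notin J$. This fixes the value $x$ of the $(j+1)$-st largest number. The variables $\xi_i$ with $i\in J$ are now independent exponential variables conditioned on $\xi_i>x+a_i$. As the exponential distribution is memoryless, each of them satisfies $\xi_i\leq x+a_i+c$ with probability at most $1-e^{-\beta c}\leq\beta c$. The event in the lemma requires this for all $i\in J$. \qed
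\end{proof}

\noindent
In a {\it tournament}, exactly one of any two distinct players beats the other. The following fact is classical.

\begin{lemma}\label{l-king}
Let $z$ be a player who beats the largest number of players in a tournament. For every other player $y$, either $z$ beats $y$, or $z$ beats a player who beats $y$.
\end{lemma}

\begin{proof}
Otherwise $y$ beats $z$ and every player beaten by $z$, so $y$ has more wins than $z$. \qed
\end{proof}

Finally, let $\varphi$ be a CNF formula in which every clause contains three distinct variables. The {\it $k$-fold game} on $\varphi$ is played by two players who cannot communicate. Clauses $C_1,\ldots,C_k$ are chosen independently and uniformly at random, and from each $C_i$ a variable $x_i$ is chosen uniformly at random. The first player sees $C_1,\ldots,C_k$ and returns, for each $i$, an assignment to the variables of $C_i$ that satisfies $C_i$. The second player sees $x_1,\ldots,x_k$ and returns, for each $i$, a value for $x_i$. They win if their $i$-th answers agree on $x_i$ for every $i$. The PCP theorem and Raz's parallel repetition theorem give the following.

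\begin{theorem}[\cite{ALMSS98,Ra98}]\label{t-raz}
There are a constant $\gamma>0$ and a polynomial-time algorithm that turns an instance of {\sc $3$-Satisfiability} into a formula $\varphi$ as above, with the following properties. If the instance is satisfiable, then so is $\varphi$. If it is not, then for every $k\geq 1$ no strategy wins the $k$-fold game on $\varphi$ with probability more than $2^{-\gamma k}$.
\end{theorem}

\section{Algorithmic Results}\label{s-alg}

We start with cuts without terminals. The algorithm merges sets of vertices that no $d$-cut can separate, until one of these sets can be cut off cheaply.

\begin{theorem}\label{t-global}
There is a polynomial-time algorithm that, given a connected graph $G$ on $n\geq 2$ vertices and an integer $1\leq d\leq n$, either finds a $(4d\lceil 32\ln n\rceil)$-cut of $G$ or correctly reports that $G$ has no $d$-cut.
\end{theorem}

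\begin{proof}
Let $M=\lceil 32\ln n\rceil$ and $k=4dM$. We maintain a partition of $V(G)$ such that each part is monochromatic in every red-blue $d$-colouring of $G$. Initially the parts are the single vertices. If only one part remains, then $G$ has no $d$-cut. As long as there are at least two parts, we apply the first of the following cases that holds.

\medskip
\noindent
{\bf Case 1.} Some vertex of a part $X$ has more than $d$ neighbours in another part $Y$.\\
By Observation~\ref{o-basic}, $X$ and $Y$ have the same colour in every red-blue $d$-colouring. We merge them.

\medskip
\noindent
{\bf Case 2.} There is a part $X$ in which every vertex has at most $k$ neighbours outside $X$.\\
As Case~1 does not hold, every vertex outside $X$ has at most $d$ neighbours in $X$. So the edges leaving $X$ form a $k$-cut, which we return.

\medskip
\noindent
{\bf Case 3.} Every part $X$ contains a vertex $v_X$ with more than $k$ neighbours outside $X$.\\
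We define a Markov chain $P$ on the parts. To move from $X$, choose one of the neighbours of $v_X$ outside $X$ uniformly at random and go to its part. As Case~1 does not hold, all entries of $P$ are less than $d/k<1/2$. By Lemma~\ref{l-walk}, there are distinct parts $Y,Y'$ and an integer $t<M$ with $\tv(P^t_Y,P^t_{Y'})\leq 1/2$. We find them by computing the first $M$ powers of $P$.

Consider a red-blue $d$-colouring. Each $v_X$ has at most $d$ neighbours of the opposite colour, so each step of the chain changes colour with probability less than $d/k=1/(4M)$. Hence, a walk of $t$ steps ends in the colour in which it started with probability more than $3/4$. If $Y$ and $Y'$ had different colours, then the set of red parts would show that $\tv(P^t_Y,P^t_{Y'})>1/2$. So they have the same colour, and we merge them.

\medskip
\noindent
There are fewer than $n$ merges, and each takes polynomial time. \qed
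\end{proof}

\noindent
To obtain Theorem~\ref{t-main1}, we run this algorithm for $d=1,2,\ldots$ until it returns a cut. This happens at the latest when $d=\cd(G)$.

The algorithm above has no control over which vertices it separates, so terminals need a different method. Theorem~\ref{t-main2} follows from the next result, by taking $p=1/32$ for the first statement and $p=\min\{1/32,n^{-\varepsilon/2}\}$ for the second.

\begin{theorem}\label{t-cluster}
There is a randomized algorithm that, given an instance of \mmd{} on $n\geq 2$ vertices and a number $0<p\leq 1/32$, returns with probability at least $1/2$ a partition whose largest disagreement is $O(p^{-1}\log^4n)$ times the optimum. Its running time is $n^{O(h)}$ times a polynomial in the input size, where $h=\lceil\ln(8n)/\ln(1/p)\rceil$.
\end{theorem}

\begin{proof}
We first describe a linear program, then a rounding procedure, and finally analyse the disagreement at a fixed vertex.

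\medskip
\noindent
{\bf Step 1.} The linear program.

\medskip
\noindent
By a {\it pair} we mean an unordered pair of distinct vertices. For a sequence $A$ of pairs and a pair $e$, let $Ae$ be the sequence obtained by appending $e$ to $A$. We write $|A|$ for the length of $A$ and $\emptyset$ for the empty sequence.

We introduce a variable $y_A\geq 0$ for every sequence $A$ with $|A|\leq h+1$, and we require $y_\emptyset=1$. The intended value of $y_A$ is $1$ if the partition separates every pair in $A$, and $0$ otherwise. For $|A|\leq h$, let $\rho_A(u,v)=y_{A\{u,v\}}$ if $u\neq v$, and let $\rho_A(u,u)=0$. Given an integer $\tau\geq 0$, we impose the following constraints for all vertices $u,v,z$ and all sequences $A$ with $|A|\leq h$:
\begin{gather}
\rho_A(u,v)\leq y_A,\qquad \rho_A(u,v)\leq\rho_A(u,z)+\rho_A(z,v),\label{e-metric}\\
\sum_{x\neq v} w^+(xv)\,\rho_A(x,v)\leq\tau y_A,\qquad \sum_{x\neq v} w^-(xv)\,(1-\rho_\emptyset(x,v))\leq\tau.\label{e-cost}
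\end{gather}
If $|A|<h$, we also require for every pair $e=\{z,z'\}$ and all vertices $u,v$ that
\begin{equation}\label{e-zoom}
\bigl|\rho_A(u,z')-\rho_A(u,z)-\rho_A(v,z')+\rho_A(v,z)\bigr|\leq 2\rho_{Ae}(u,v).
\end{equation}

Suppose that a partition has largest disagreement at most $\tau$. Then its intended values clearly satisfy \eqref{e-metric} and \eqref{e-cost}. They also satisfy \eqref{e-zoom}. Indeed, the left-hand side is at most $2$, and it is $0$ unless the partition separates $\{u,v\}$, $e$ and all pairs of $A$. By binary search we find the least integer $\tau$ for which the program is feasible, together with a solution. This $\tau$ is at most the optimum.

For $|A|\leq h$ and $y_A>0$, let $d_A=\rho_A/y_A$. Then $d_A$ is a pseudometric on $V$. By \eqref{e-cost}, for every vertex $v$ and every $r>0$,
\begin{equation}\label{e-far}
\sum_{u:\ d_A(u,v)>r} w^+(uv)\leq\tau/r.
\end{equation}

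\medskip
\noindent
{\bf Step 2.} The rounding procedure.

\medskip
\noindent
Fix a linear order on $V$, and set
\[
L=\ln(2n),\qquad R=\frac{p}{896L},\qquad m=\frac{R}{56L},\qquad \beta=\frac{2L}{R}.
\]
These values satisfy
\begin{equation}\label{e-param}
7\beta m=1/4,\qquad 16R^2=pm,\qquad 7m\leq R/2,\qquad R\leq 1/4.
\end{equation}
For a sequence $A$ with $|A|\leq h$ and $y_A>0$, the {\it call} $A$ computes a map $c_A\colon V\to V$. We think of $c_A(u)$ as the centre of the cluster of $u$. If $|A|=h$, then $c_A$ is the identity. Otherwise the call proceeds as follows, using fresh randomness.

\begin{enumerate}
\item For each $z\in V$, draw an independent exponential random variable $\xi_z$ with rate $\beta$. Condition on the event that $\xi_z\leq R/2$ for all $z$. This event has probability at least $1-ne^{-L}=1/2$. The {\it score} of $z$ at a vertex $u$ is $\sigma_z(u)=\xi_z-d_A(u,z)$.
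\item For each pair $e=\{z,z'\}$ with $z<z'$, let $g_e=\sigma_z-\sigma_{z'}$. The pair is {\it close} if $0<d_A(z,z')\leq 2R$. We decide for each vertex $u$ which of $z$ and $z'$ {\it beats} the other {\it at} $u$.
\begin{itemize}
\item If $e$ is not close, then $z$ beats $z'$ at $u$ if and only if $g_e(u)\geq 0$.
\item If $e$ is close, then $y_{Ae}>0$. Compute $c_{Ae}$ by the call $Ae$, and draw $\theta_e$ uniformly from $[-m/2,m/2]$. Then $z$ beats $z'$ at $u$ if and only if $g_e(c_{Ae}(u))\geq\theta_e$.
\end{itemize}
\item This defines a tournament on $V$ for each vertex $u$. Let $c_A(u)$ be the vertex with the most wins at $u$, where ties are broken by the fixed order.
\end{enumerate}

\noindent
The algorithm returns the partition of $V$ into the non-empty sets $c_\emptyset^{-1}(z)$. There are $n^{O(h)}$ calls and the linear program has $n^{O(h)}$ variables and constraints, which gives the stated running time.\footnote{For readability we draw real numbers. Rounding each $\xi_z$ down to a multiple of $m$, and each $\theta_e$ to a multiple of $R^2$, affects only the constants.}

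Let $e=\{z,z'\}$ be a close pair of the call $A$. We divide \eqref{e-zoom} by $y_A$ and use $y_{Ae}/y_A=d_A(z,z')\leq 2R$. This gives
\begin{equation}\label{e-lip}
|g_e(u)-g_e(v)|\leq 4R\cdot d_{Ae}(u,v)\qquad\text{for all }u,v\in V.
\end{equation}

\begin{nclaim}\label{c-radius}
For every call $A$ and every vertex $u$, we have $d_A(u,c_A(u))\leq R$. Moreover, if $|A|<h$, then
\begin{enumerate}
\item[(a)] $z$ beats $z'$ at $u$ whenever $\sigma_z(u)>\sigma_{z'}(u)+m$, and
\item[(b)] $\sigma_{c_A(u)}(u)\geq\max_z\sigma_z(u)-2m$.
\end{enumerate}
\end{nclaim}

\begin{claimproof}
We use downward induction on $|A|$. The case $|A|=h$ is trivial, so let $|A|<h$. Statement~(a) is clear for a pair that is not close. For a close pair $e$, the induction hypothesis, \eqref{e-lip} and \eqref{e-param} give $|g_e(c_{Ae}(u))-g_e(u)|\leq 4R^2\leq m/2$. As $|\theta_e|\leq m/2$, statement~(a) follows.

By~(a), a vertex can only beat vertices whose score exceeds its own by at most $m$. So (b) follows from Lemma~\ref{l-king}. Finally, $\sigma_u(u)\geq 0$, so~(b) gives $d_A(u,c_A(u))\leq R/2+2m\leq R$.
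\end{claimproof}

\noindent
{\bf Step 3.} The disagreement at a fixed vertex $v$.

\medskip
\noindent
By Claim~\ref{c-radius}, any two vertices in the same part are at $d_\emptyset$-distance at most $2R\leq 1/2$. By \eqref{e-cost}, the weights $w^-$ therefore contribute at most $2\tau$ to the disagreement at $v$. The weights $w^+$ contribute $W_\emptyset$, where
\[
W_A=\sum_{u:\ c_A(u)\neq c_A(v)}w^+(uv).
\]
We will show that $W_\emptyset=O(\tau p^{-1}\log^4n)$ with probability at least $1-1/(2n)$. The theorem then follows by a union bound over $v$.

Consider a call $A$ with $|A|<h$. Let $\sigma^*=\max_z\sigma_z(v)$, and let
\[
Q_A=\{z\in V\;|\;\sigma_z(v)\geq\sigma^*-7m\}.
\]
The {\it children} of $A$ are the close pairs contained in $Q_A$. A child $e$ is {\it active} if $|g_e(v)-\theta_e|\leq 8R^2$. Given the variables $\xi_z$, the children are active independently, each with probability at most $16R^2/m=p$. Lemma~\ref{l-shift} and \eqref{e-param} give
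\begin{equation}\label{e-tail}
\Pr[\,|Q_A|\geq j+1\,]\leq 2\cdot 4^{-j}\qquad\text{for all }j\geq 1,
\end{equation}
where the factor $2$ accounts for the conditioning on $\xi_z\leq R/2$.

\begin{nclaim}\label{c-stable}
Let $|A|<h$ and $d_A(u,v)\leq m$. If every child of $A$ has the same winner at $u$ as at $v$, then $c_A(u)=c_A(v)$.
\end{nclaim}

\begin{claimproof}
As $\sigma^*\geq 0$, every $z\in Q_A$ satisfies $d_A(v,z)\leq R/2+7m\leq R$. Hence, a pair $e$ in $Q_A$ is either a child or consists of two vertices at distance $0$. In the second case $g_e$ is constant. So the tournaments at $u$ and at $v$ agree on $Q_A$.

The scores of a vertex at $u$ and at $v$ differ by at most $m$. By Claim~\ref{c-radius}(b), both $c_A(u)$ and $c_A(v)$ therefore belong to $Q'=\{z\;|\;\sigma_z(v)\geq\sigma^*-4m\}$. If $z\in Q'$ and $z'\notin Q_A$, then the score of $z$ exceeds that of $z'$ by more than $3m$ at $v$, and thus by more than $m$ at $u$. By Claim~\ref{c-radius}(a), $z$ beats $z'$ at both $u$ and $v$. Hence, every vertex of $Q'$ has the same number of wins at $u$ as at $v$. As ties are broken in the same way, $c_A(u)=c_A(v)$.
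\end{claimproof}

\begin{nclaim}\label{c-rec}
If $|A|<h$, then
\[
W_A\leq\frac{\tau}{m}+\sum_{e\text{ inactive child}}\frac{\tau}{m}+\sum_{e\text{ active child}}W_{Ae}.
\]
\end{nclaim}

\begin{claimproof}
By \eqref{e-far}, the vertices $u$ with $d_A(u,v)>m$ contribute at most $\tau/m$ to $W_A$. By Claim~\ref{c-stable}, for every other vertex $u$ that contributes, some child $e$ has different winners at $u$ and at $v$. We bound the total weight $w^+(uv)$ of the vertices $u$ for which this happens for a given child $e$.

For such a vertex $u$ we have $c_{Ae}(u)\neq c_{Ae}(v)$, so the total weight is at most $W_{Ae}$. Now suppose that $e$ is inactive. Let $u$ be any vertex with $d_{Ae}(u,v)\leq R$. By Claim~\ref{c-radius}, $d_{Ae}(c_{Ae}(u),v)\leq 2R$. Then \eqref{e-lip} gives
\[
|g_e(c_{Ae}(u))-g_e(v)|\leq 8R^2<|g_e(v)-\theta_e|.
\]
Hence, $e$ has the same winner at all these vertices $u$, which include $v$ itself. By \eqref{e-far}, the remaining vertices have total weight at most $\tau/R\leq\tau/m$.
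\end{claimproof}

It remains to show that the recursion in Claim~\ref{c-rec} dies out quickly. The call $\emptyset$ is {\it reached}, and a call $Ae$ is {\it reached} if $A$ is reached and $e$ is an active child of $A$. Let $q=\max\{8,\lceil\log_4(32n)\rceil\}$. A call $A$ is {\it bad} if $|A|=h$, or if $|A|<h$ and $|Q_A|>q$. Let $Z_A=0$ if $A$ is bad, and otherwise let
\[
Z_A=(\text{number of children of }A)+\sum_{e\text{ active child}}Z_{Ae}.
\]
Suppose that no reached call is bad. Then Claim~\ref{c-rec} and downward induction on $|A|$ show that every reached call $A$ satisfies
\begin{equation}\label{e-final}
W_A\leq (1+2Z_A)\,\tau/m.
\end{equation}

\begin{nclaim}\label{c-bad}
The probability that some reached call is bad is at most $1/(4n)$.
\end{nclaim}

\begin{claimproof}
By \eqref{e-tail}, the expected number of children of a call is at most
\[
\Ex\binom{|Q_A|}{2}=\sum_{j\geq 1}j\cdot\Pr[\,|Q_A|\geq j+1\,]\leq\frac89 .
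\]
So the expected number of reached calls of length $i$ is at most $p^i$. A call of length $h$ is therefore reached with probability at most $p^h\leq 1/(8n)$. Whether a call is reached is independent of the randomness used in that call. Hence, some reached call has $|Q_A|>q$ with probability at most $\sum_{i\geq 0}p^i\cdot 2\cdot 4^{-q}\leq 1/(8n)$.
\end{claimproof}

\begin{nclaim}\label{c-mgf}
Let $\lambda=1/(2q)$. Every call $A$ satisfies $\Ex\exp(\lambda Z_A)\leq\exp(16\lambda)$.
\end{nclaim}

\begin{claimproof}
We again use downward induction, the case $|A|=h$ being trivial. Condition on the variables $\xi_z$ of the call $A$, and suppose that $|Q_A|=j+1\leq q$. There are at most $N_j=\binom{j+1}{2}$ children, and their contributions to $Z_A$ are independent. We have $16\lambda\leq 1$ and $p\leq 1/32$. So, by the induction hypothesis, each child contributes a factor of at most
\[
\exp(\lambda)\bigl(1+p(\exp(16\lambda)-1)\bigr)\leq\exp(\lambda)(1+32p\lambda)\leq\exp(2\lambda)
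\]
to the conditional expectation of $\exp(\lambda Z_A)$. Moreover, $2\lambda N_j\leq j/2$. The conditional expectation is therefore at most
\[
\exp(2\lambda N_j)\leq 1+2\lambda N_j\exp(j/2)\leq 1+2\lambda N_j2^j.
\]
If $|Q_A|>q$, then it is equal to $1$. By \eqref{e-tail},
\[
\Ex\exp(\lambda Z_A)\leq 1+4\lambda\sum_{j\geq 1}\binom{j+1}{2}2^{-j}=1+16\lambda\leq\exp(16\lambda).
\]
This proves the claim.
\end{claimproof}

\noindent
By Claim~\ref{c-mgf} and Markov's inequality, $Z_\emptyset\leq 16+2q\ln(4n)=O(\log^2n)$ with probability at least $1-1/(4n)$. We also have $1/m=O(p^{-1}\log^2n)$. Claim~\ref{c-bad} and \eqref{e-final} now give $W_\emptyset=O(\tau p^{-1}\log^4n)$ with probability at least $1-1/(2n)$, as required. \qed
\end{proof}

\section{Hardness Results}\label{s-hard}

Both parts of Theorem~\ref{t-main3} follow from one reduction.

\begin{theorem}\label{t-reduction}
Given an instance $I$ of {\sc $3$-Satisfiability} of size $\ell\geq 2$ and an integer $d\geq 1$, we can construct in time $2^{O(d^2\log(\ell d))}$ a connected graph $G$ of diameter at most~$3$ with the following properties. If $I$ is satisfiable, then $G$ has a matching cut. If $I$ is not satisfiable, then $G$ has no $d$-cut.
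\end{theorem}

\begin{proof}
Let $\varphi$ and $\gamma$ be given by Theorem~\ref{t-raz}. Let $k$ be the least positive integer with $2^{-\gamma k}<d^{-4}$, so $k=O(\log(d+1))$.

A {\it term} is an assignment of truth values to at most $2d+3k$ variables of $\varphi$. We allow the empty term, and we write $\dom(a)$ for the set of variables assigned by a term $a$. For $x\in\dom(a)$, let $a-x$ be the term obtained by leaving $x$ unassigned. A term {\it falsifies} a clause if it makes all three literals false. Two terms {\it conflict} if they give different values to some variable. A {\it node} is a set of at most $d+1$ pairwise conflicting terms. In particular, $\emptyset$ is a node.

We call two nodes {\it linked} in the following two situations.
\begin{itemize}
\item[(L1)] The nodes are $S$ and $S\setminus\{a\}$, where $a\in S$ falsifies a clause.
\item[(L2)] The nodes are $S$ and $(S\setminus\{a\})\cup\{a_0,a_1\}$, where $a\in S$, and $a_0,a_1$ are the two extensions of $a$ to one further variable.
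\end{itemize}
A {\it class} is an equivalence class of the equivalence relation generated by the links.

A node $B$ is a {\it base} if it has at most $d$ terms, each of which assigns at most $2d$ variables. For a base $B$ and a set $T$ of at most $3k$ variables, let $\Sigma(B,T)$ consist of the terms that extend some $a\in B$ to exactly the variables $\dom(a)\cup T$ and falsify no clause. Any two distinct terms of $\Sigma(B,T)$ conflict.

A {\it star} consists of a node, its {\it centre}, and a list of nodes, its {\it leaves}. We take the following stars.
\begin{itemize}
\item[(S1)] For every node $S$: the centre is $S$, and the leaves are the nodes $S\setminus\{a\}$ with $a\in S$.
\item[(S2)] For every node $S$ and every $a\in S$: the centre is $S$, and the leaves are the nodes $(S\setminus\{a\})\cup\{a-x\}$, for all $x\in\dom(a)$ such that $a-x$ conflicts with every term of $S\setminus\{a\}$.
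\item[(S3)] For every set $\Sigma(B,T)$ and every choice of $d+1$ pairwise disjoint non-empty subsets of it, each of size at most $d$: the centre is $\emptyset$, and the leaves are these subsets.
\end{itemize}

\noindent
We now build $G$.
\begin{itemize}
\item For every class, take a clique on $2d+1$ vertices. Each vertex added below to a clique is made adjacent to all other vertices of that clique.
\item For every star, add a new vertex $v$ to the clique of its centre. For each leaf that is not in the class of the centre, add a new vertex to the clique of that leaf and join it to $v$.
\item For every two distinct cliques, add a new vertex to each and join these two vertices.
\end{itemize}

\noindent
By the last item, $G$ is connected and has diameter at most~$3$. The formula $\varphi$ has $\ell^{O(1)}$ variables, so there are $2^{O(d\log\ell)}$ terms and $2^{O(d^2\log\ell)}$ nodes. Every set $\Sigma(B,T)$ has at most $d\cdot 2^{3k}=(d+1)^{O(1)}$ elements, so it gives rise to $2^{O(d^2\log(d+1))}$ stars of type (S3). Hence, $G$ can be constructed within the stated time.

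\medskip
\noindent
First suppose that $I$ is satisfiable, and let $\alpha$ be a satisfying assignment of $\varphi$. Colour a node red if $\alpha$ extends one of its terms, and blue otherwise. Linked nodes have the same colour, so this gives a colouring of the cliques of $G$. Both colours occur, as $\emptyset$ is blue and the node consisting of the empty term is red.

In every star, at most one leaf differs in colour from the centre. For (S1) and (S3) this holds because $\alpha$ cannot extend two conflicting terms. For (S2), the leaf for $x$ differs from the centre only if $x$ is the unique variable on which $\alpha$ and $a$ disagree. Apart from the vertices added for centres of stars, every vertex of $G$ has at most one neighbour outside its clique. So we have a red-blue $1$-colouring, and $G$ has a matching cut.

\medskip
\noindent
Now suppose that $G$ has a red-blue $d$-colouring. We will show that $I$ is satisfiable. By Observation~\ref{o-basic}, each of our cliques is monochromatic. Give every node the colour of the clique of its class. Then linked nodes have the same colour, and in every star at most $d$ leaves differ in colour from the centre. By symmetry we may assume that $\emptyset$ is blue. As both colours are used, some node is red. The stars of type (S1) immediately give the following.

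\begin{nclaim}\label{c-delete}
Every red node with $d+1$ terms contains a red node with $d$ terms.
\end{nclaim}

\noindent
The red nodes could at first consist of long terms only. The next claim rules this out, and so leaves room for refining them.

\begin{nclaim}\label{c-base}
There is a red base.
\end{nclaim}

\begin{claimproof}
By Claim~\ref{c-delete}, there is a red node with at most $d$ terms. Choose such a node $B$ with $\sum_{a\in B}|\dom(a)|$ as small as possible. Suppose that some $a\in B$ assigns more than $2d$ variables. For each other term of $B$, mark one variable on which it conflicts with $a$. More than $d$ variables of $a$ remain unmarked, and each of them gives a leaf of the star of type (S2) for $B$ and $a$. One of these leaves is red, which contradicts the choice of $B$.
\end{claimproof}

\noindent
Fix a red base $B$. For a set $T$ of at most $3k$ variables, a {\it $T$-witness} is a red node that is contained in $\Sigma(B,T)$ and has at most $d$ terms. As $\emptyset$ is blue, every $T$-witness is non-empty.

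\begin{nclaim}\label{c-refine}
Let $T'$ be a set of at most $3k$ variables. Let $S$ be either $B$ or a $T$-witness for some $T\subseteq T'$. Then there is a $T'$-witness in which every term extends a term of $S$.
\end{nclaim}

\begin{claimproof}
We modify $S$ while keeping it red and of size at most $d$. Suppose that some $b\in S$ does not assign a variable $x\in T'$. Replace $b$ by its two extensions to $x$. The result is a node, since every term that arises extends some $a\in B$ and assigns only variables of $\dom(a)\cup T'$. It is red by (L2). If it has $d+1$ terms, then we delete one by Claim~\ref{c-delete}.

Each such step decreases $\sum_{b\in S}3^{|T'\setminus\dom(b)|}$, so eventually every term assigns all of $T'$. We then use (L1) to delete the terms that falsify a clause. What remains is a $T'$-witness with the required property.
\end{claimproof}

\noindent
For every set $T$ of at most $3k$ variables, choose an inclusion-wise maximal family of pairwise disjoint $T$-witnesses, and let $\Lambda(T)$ be its union. The family is non-empty by Claim~\ref{c-refine}. It has at most $d$ members, since $d+1$ of them would be red leaves of a star of type (S3), whose centre is blue. Hence, $1\leq|\Lambda(T)|\leq d^2$. By maximality, $\Lambda(T)$ intersects every $T$-witness.

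\begin{nclaim}\label{c-lists}
If $T\subseteq T'$ and $|T'|\leq 3k$, then some term of $\Lambda(T')$ extends some term of $\Lambda(T)$.
\end{nclaim}

\begin{claimproof}
Apply Claim~\ref{c-refine} to a $T$-witness contained in $\Lambda(T)$. The resulting $T'$-witness intersects $\Lambda(T')$.
\end{claimproof}

\noindent
We use these lists to play the $k$-fold game on $\varphi$. Let $T'$ be the set of variables of the clauses $C_1,\ldots,C_k$, and let $T=\{x_1,\ldots,x_k\}\subseteq T'$. The first player answers according to a uniformly random term of $\Lambda(T')$. This term assigns all of $T'$ and falsifies no clause, so it satisfies $C_1,\ldots,C_k$. The second player answers according to a uniformly random term of $\Lambda(T)$. By Claim~\ref{c-lists}, they win with probability at least $d^{-4}>2^{-\gamma k}$. By averaging, some deterministic strategy does at least as well. Theorem~\ref{t-raz} now shows that $I$ is satisfiable. \qed
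\end{proof}

\medskip
\noindent
{\it Proof of Theorem~\ref{t-main3}.}
For fixed $d$, the reduction of Theorem~\ref{t-reduction} takes polynomial time. This proves~(i).

For~(ii), we may assume that $\varepsilon<1/2$. Take $d=\lceil(\log\ell)^{1/\varepsilon}\rceil$. The reduction then takes quasi-polynomial time, and the number $n$ of vertices of $G$ satisfies $\log n=O(d^2\log\ell)=O(d^{2+\varepsilon})$. As $(2+\varepsilon)(1/2-\varepsilon)<1$, we have $\log^{1/2-\varepsilon}n\leq d$ for all sufficiently large $\ell$. So an algorithm with ratio $\log^{1/2-\varepsilon}n$ returns a $d$-cut of $G$ if and only if $I$ is satisfiable. If it runs in quasi-polynomial time, then $\NP\subseteq\QP$. \qed

\section{Conclusions}\label{s-con}

We showed that the cut degree can be approximated within a polylogarithmic factor, and that a polylogarithmic loss is necessary unless $\NP\subseteq\QP$. In quasi-polynomial time the same holds for cuts with terminals and for min-max correlation clustering. Three questions remain.

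First, our exponents do not match. For \mcd{} the best ratio lies between $\log^{1/2-\varepsilon}n$ and $O(\log n)$. Which end is correct? A better algorithm must do more than merge inseparable vertices and cut off a single part. Indeed, any two vertices of the hypercube are separated by a matching cut, while every vertex has degree $\log_2 n$.

Second, our polylogarithmic ratio for \stc{} and \mmd{} needs quasi-polynomial time, because the rounding conditions on up to $\Theta(\log n)$ pairs. Can such a ratio be achieved in polynomial time?

Finally, Theorems~\ref{t-known1} and~\ref{t-main3} tell us for which bounds on the diameter or radius it is hard to distinguish graphs with a matching cut from graphs with no $d$-cut. The corresponding question for the $H$-free graphs studied in~\cite{LMPS24} is natural. For which graphs $H$ can the cut degree of $H$-free graphs be approximated within a constant factor in polynomial time?

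\end{document}
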